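\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{Example}{Example}
\newtheorem{Remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sym}{\mathcal{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\trace}{\operatorname{trace}}

\title{\Large Can two by two blocks imitate a semidefinite program?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Khachiyan's example shows that a few $2\times2$ semidefinite constraints can generate numbers with exponentially many digits. Still, such constraints are tame: each can be replaced, up to error $\eps$, by $O(\log(1/\eps))$ linear inequalities. If larger blocks could be broken down at a similar price, then semidefinite programs (SDPs) would reduce to linear or second order cone programs at polynomial cost per digit.

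We prove that this fails already for $3\times3$ blocks. Every linear or second order cone program that approximates the $n\times n$ semidefinite cone within $\eps$ has size at least $\eps^{-\max\{(n-2)/4,\,(n-4)/2\}}$, while size $\eps^{-(n-2)/2}$ is enough, both up to logarithmic factors. For every $k\ge2$, it also takes a power of $1/\eps$ many blocks of order $k$ to imitate one block of order $k+1$. As consequences, we obtain SDPs of size $O(m)$ whose second order cone approximations have doubly exponential size; and, for each $\eta>0$, explicit polytopes of fixed dimension with $V$ vertices and extension complexity at least $V^{1-\eta}$.
\end{abstract}

\section{Introduction}

\paragraph{Two by two blocks and high precision}
In an SDP feasibility problem we are given symmetric matrices $A_i$ and $B$, and we look for an $x$ with
\begin{equation}\label{P}\tag{$P$}
x_1A_1+\dots+x_mA_m+B\succeq0 .
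\end{equation}
No polynomial time algorithm is known for this task, and a main reason is the size of the numbers involved. Khachiyan's system
\begin{equation}\label{Kh}\tag{\emph{Khachiyan}}
x_m\ge2,\qquad \begin{pmatrix}x_i&x_{i+1}\\x_{i+1}&1\end{pmatrix}\succeq0\quad(i=1,\dots,m-1)
\end{equation}
forces $x_1\ge2^{2^{m-1}}$. Pataki and Touzov \cite{PT} showed that a similar hierarchy of variables is hidden in every strictly feasible SDP whose dual system has singularity degree at least two. They find it by changing variables, and then reading off $2\times2$ principal minors.

Blocks of order two are also easy to approximate. Ben-Tal and Nemirovski \cite{BTN} showed that, with the help of extra variables, $O(\log(1/\eps))$ linear inequalities describe such a block within $\eps$. So each digit of accuracy costs only a constant number of inequalities.

\paragraph{Larger blocks and high precision}
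These two facts suggest a plan for \eqref{P}. We replace each large block by a small system of $2\times2$ blocks, or of linear inequalities, which is accurate to very many digits. Then we solve the simpler problem. The plan is all the more tempting since a strongly polynomial algorithm for linear programming has been announced \cite{OAI,Comin}. There is even reason to hope that $2\times2$ blocks do better than linear inequalities, since \eqref{Kh} produces exponentially many digits at linear cost.

Known lower bounds say that such a replacement cannot be exact, and that it becomes expensive when the order $n$ of the block grows. They leave open what happens when $n$ is fixed and the accuracy grows. This is the relevant regime for the many SDPs that consist of small blocks. So we ask:
\begin{gather}
\text{Can $\operatorname{polylog}(1/\eps)$ blocks of order two imitate a block of order three within $\eps$?}\label{Q1}\\
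\text{Is there any $k\ge2$ for which blocks of order $k$ can imitate a larger block at this price?}\label{Q2}
\end{gather}

\paragraph{Contributions}
We answer both questions with ``no''. Thus the construction of Ben-Tal and Nemirovski is the only one of its kind. Informally, our main result is the following.

\medskip\noindent
{\bf Informal Theorem \ref{thm1}} {\em Fix $n\ge3$. Up to logarithmic factors, the smallest linear or second order cone program that approximates an $n\times n$ semidefinite constraint within $\eps$ has size between
\[
\eps^{-\max\{(n-2)/4,\,(n-4)/2\}}\qquad\text{and}\qquad\eps^{-(n-2)/2}.
\]
The lower bound allows any number of extra variables, and arbitrary real coefficients.}
\medskip

So the cost is exponential in the number of digits, and we determine its exponent within an additive $1$ for all $n$. For comparison, imposing $v^\top Xv\ge0$ for all $v$ in a net of the unit sphere takes $O(\eps^{-(n-1)/2})$ inequalities and no extra variables. However large $n$ is, extra variables and $2\times2$ blocks together save at most a factor of about $\eps^{-3/2}$ over this naive method.

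Theorem \ref{thm2} gives a lower bound of the form $\eps^{-c}$ for blocks of any order $k<n$. We then draw three consequences.
\begin{itemize}
\item Exponential size solutions turn our bound into a doubly exponential gap. We give an SDP with $O(m)$ blocks of order two and one block of order three, which no second order cone program of size less than $2^{2^{m-3}}$ approximates within distance $1$ (Example \ref{ex2}).
\item A second order cone formulation that correctly classifies all $3\times3$ matrices with $L$ bit entries has size $2^{\Omega(L)}$ (Corollary \ref{cor}).
\item For each $\eta>0$ there are explicit polytopes of fixed dimension, with $V$ vertices and extension complexity at least $V^{1-\eta}$ (Theorem \ref{thm3}).
\end{itemize}
Our bounds are unconditional, but they are about formulations. We do not settle whether \eqref{P} can be solved in polynomial time, and we do not rule out algorithms that adapt their approximation as they go.

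\paragraph{Related work}
Porkolab and Khachiyan \cite{PK} decide \eqref{P} in polynomial time in fixed dimension. In general the problem is at least as hard as comparing numbers given by arithmetic circuits \cite{TV}, and it was recently placed in the counting hierarchy \cite{Mei}.

The closest results to ours are of two kinds. The first kind concerns exact formulations. Fawzi \cite{Faw1} proved that the $3\times3$ semidefinite cone has no second order cone representation. Averkov \cite{Ave} extended this to all block sizes, and Saunderson \cite{Sau} to further cones. These proofs use Tur\'an and Ramsey type arguments, and do not give a polynomial rate; see Remark \ref{rem-exact}.

The second kind concerns approximations with growing $n$. Braun, Fiorini, Pokutta and Steurer \cite{BFPS} and Fawzi \cite{Faw2} proved superpolynomial lower bounds in $n$ for linear programs, and Song and Parrilo \cite{SP} did so for small semidefinite blocks. For fixed $n$ these bounds do not grow with $1/\eps$. We know of no earlier lower bound that is a power of $1/\eps$.

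As to polytopes of fixed dimension, extension complexity of order $\sqrt V$ occurs for generic polygons \cite{FRT} and for random polytopes \cite{KSZ}. Kwan, Sauermann and Zhao \cite{KSZ} reach $V^{1-o(1)}$ when the dimension is allowed to be $V^{o(1)}$. To our knowledge, no exponent above $1/2$ was known in fixed dimension.

We borrow several tools. The passage from formulations to factorizations is due to Yannakakis \cite{Yan} and to Gouveia, Parrilo and Thomas \cite{GPT}; the idea of rescaling the factors is from \cite{BDP}. Lemma \ref{lem-fourier} is a form of the classical smoothing property of the Radon transform. Related estimates drive the high-low method in incidence geometry \cite{CPZ} and the discrepancy bound of \cite{HHL}. The way we add up entropies in Lemma \ref{lem-sum} follows the direct sum arguments of communication complexity \cite{BJKS,BBCR}, which were brought to extended formulations in \cite{BM,BP}.

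\paragraph{The plan of the paper}
Subsection \ref{sec-prelim} collects background. Subsection \ref{sec-state} states the two main theorems and illustrates them. We prove Theorem \ref{thm1} in Subsection \ref{sec-proof1}, and Theorem \ref{thm2} in Subsection \ref{sec-proof2}. Section \ref{sec-exact} treats exact formulations, and Section \ref{sec-concl} lists open questions. Besides SDP duality, we need only Plancherel's theorem and standard facts about entropy.

\subsection{Notation and preliminaries}\label{sec-prelim}

\paragraph{Matrices and constants}
We write $\Sym^n$ for the symmetric $n\times n$ matrices, $A\bullet B=\trace(AB)$, and $\|A\|$ for the spectral norm. For vectors, $x\cdot y$ is the inner product and $|x|$ is the Euclidean norm. Logarithms are natural, and measurable means Borel measurable.

The orders of the matrices are fixed throughout. The letters $c$ and $C$ denote positive constants that depend only on such fixed parameters, and may change from line to line. For quantities that depend on a small parameter $\delta$, we write $T\gtrsim G$ if $T\ge G/\log^C(1/\delta)$ for all small enough $\delta$.

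\begin{Definition}
A set $P$ has a {\em $(k,N)$-lift} if
\[
P=\{\pi(u)\,:\,\A_1(u)\succeq0,\dots,\A_N(u)\succeq0\},
\]
where $u$ ranges over a Euclidean space of any dimension, $\pi$ is an affine map, and the $\A_j$ are affine maps into $\Sym^k$. Let
\[
K_n=\{X\in\Sym^n\,:\,X\succeq0,\ \trace X\le1\}.
\]
We let $N_k(n,\eps)$ be the least $N$ such that some set with a $(k,N)$-lift is within Hausdorff distance $\eps$ of $K_n$.
\end{Definition}

Linear equations are free in this model, since we can eliminate them, and smaller blocks can be padded with zeros. The case $k=1$ is linear programming. The case $k=2$ covers second order cone programming, since a Lorentz cone of dimension $s$ has a $(2,s)$-lift.

\paragraph{Entropy}
For a random vector $U$ with a bounded, compactly supported density, $h(U)$ is its differential entropy. We use the following facts \cite[Chapter 8]{CT}. Entropy obeys the chain rule, and conditioning on more can only decrease it. If $J$ takes $T$ values, then $h(U\mid J)\ge h(U)-\log T$. Finally, $h(U)\le-\E\log g(U)$ for every probability density $g$ (Gibbs' inequality). In particular, $h(U)$ is at most the logarithm of the volume of the support.

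\paragraph{Factorizations}
The next statement is known in essence \cite{GPT,BDP}. We prove the version that we need.

\begin{Proposition}\label{prop}
Suppose $P$ has a $(k,N)$-lift. Let $X_i$ be finitely many points of $P$, and let $\ell_l$ be finitely many affine functions that are nonnegative on $P$, with $\ell_l(X_i)\le1$ for all $i,l$. Then there are vectors $a_j(i),b_j(l)\in\R^k$ of norm at most $\sqrt k$ such that
\[
\ell_l(X_i)=\sum_{j=1}^{k^2(N+1)}\bigl(a_j(i)\cdot b_j(l)\bigr)^2\qquad\text{for all }i,l.
\]
\end{Proposition}

\begin{proof}
Let $\bar u$ be in the relative interior of the feasible set of the lift. Restrict $u$ to the affine hull of this set, and restrict each $\A_j$ to the range of $\A_j(\bar u)$. The feasible set does not change, and the system is now strictly feasible. By strong duality,
\[
\ell_l(\pi(u))=c_l+\sum_{j=1}^NB_j(l)\bullet\A_j(u)
\]
for some $c_l\ge0$ and $B_j(l)\succeq0$. Choose a feasible $u_i$ with $\pi(u_i)=X_i$, and let $A_j(i)=\A_j(u_i)$. We treat $c_l$ as one more block, of order one.

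Fix $j$, and restrict all $A_j(i)$ and $B_j(l)$ to the sum of the ranges of the $A_j(i)$. Take a matrix of maximum determinant in the convex hull of the $A_j(i)$. After a congruence on the $A_j(i)$, and the inverse congruence on the $B_j(l)$, this matrix is the identity. Then $\trace B_j(l)=I\bullet B_j(l)\le1$. Also, the derivative of $\det((1-s)I+sA_j(i))$ at $s=0$ is nonpositive, so $\trace A_j(i)\le k$. It remains to write each of these matrices as a sum of $k$ matrices of the form $vv^\top$.
\end{proof}

\section{Main results and proofs}

\subsection{Statement of Theorems \ref{thm1} and \ref{thm2}}\label{sec-state}

\begin{Theorem}\label{thm1}
Fix $n\ge3$ and $k\in\{1,2\}$. As $\eps\to0$,
\[
N_k(n,\eps)\gtrsim\eps^{-\max\{(n-2)/4,\,(n-4)/2\}}\qquad\text{and}\qquad N_k(n,\eps)\le C\eps^{-(n-2)/2}\log(1/\eps).
\]
\end{Theorem}

\begin{Theorem}\label{thm2}
Fix $n>k\ge2$, and let
\[
\gamma=\max\Bigl\{\frac1{2^{k+1}-3},\ \frac{n-k-3}{k+1}\Bigr\}.
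\]
As $\eps\to0$, we have $N_k(n,\eps)\gtrsim\eps^{-\gamma}$ and $N_k(n,\eps)\le C\eps^{-(n-k)/2}$.
\end{Theorem}

Together with \cite{BTN}, these theorems show that $N_k(n,\eps)$ is polylogarithmic in $1/\eps$ exactly when $n\le\max\{k,2\}$.

Two examples mark the extremes. The first explains why order two is cheap, and we will use it in the proofs.

\begin{Example}[Folding, after \cite{BTN}]\label{ex1}
For $a,b\in\R^2$ we can write
\[
(a\cdot b)^2=\tfrac12|a|^2|b|^2\bigl(1-\cos(\alpha-\beta)\bigr),
\]
where $\alpha\in[0,2\pi]$ depends only on $a$, and $\beta\in[0,2\pi]$ only on $b$. Now suppose $\alpha,\beta\in[0,2\phi]$ with $\phi\le\pi$, and fold the interval in half: let $\alpha'=|\alpha-\phi|$ and $\beta'=|\beta-\phi|$. Then
\[
1-\cos(\alpha-\beta)=1-\cos(\alpha'-\beta')+2\sin\alpha'\sin\beta'\,\bigl(\one_{\alpha>\phi}\one_{\beta<\phi}+\one_{\alpha<\phi}\one_{\beta>\phi}\bigr).
\]
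After $\nu$ folds, both angles are at most $2\pi/2^\nu$. So for bounded $a$ and $b$, the function $(a\cdot b)^2$ is within $\eta$ of a sum of $O(\log(1/\eta))$ products $u(a)v(b)$ with $u,v\ge0$.
\end{Example}

\begin{Example}[Khachiyan's chain with one block of order three]\label{ex2}
Consider the SDP with variables $X\in\Sym^3$, $\lambda_0,\dots,\lambda_{m-1}$ and $\nu_0,\dots,\nu_{m-1}$,
\begin{equation}\label{big}
X\succeq0,\qquad\trace X\le2\lambda_0-\sum_{i=0}^{m-1}\nu_i,\qquad
\begin{pmatrix}4\lambda_{i+1}&\lambda_i\\\lambda_i&\nu_i\end{pmatrix}\succeq0\quad(i=0,\dots,m-1),
\end{equation}
where $\lambda_m=1$. The $2\times2$ blocks are dual to those in \eqref{Kh}, a device also used in \cite{TV,BLS}.

Let $c_i=2^{2^i}$. Testing the $i$th block with the vector $(c_i/2,-1)$ gives $c_i\lambda_i-\nu_i\le c_{i+1}\lambda_{i+1}$. Adding these inequalities, we get $\trace X\le c_m$. All of them are tight at the feasible choice $\lambda_i=2c_i\lambda_{i+1}$, $\nu_i=c_i^2\lambda_{i+1}$. So the projection of \eqref{big} to the $X$ space is $c_mK_3$.

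Suppose a set with a $(2,N)$-lift is within distance $1$ of this projection. By Theorem \ref{thm1} with $\eps=1/c_m$, for large $m$ we have
\[
N\ge c_m^{1/8}=2^{2^{m-3}}.
\]
Had $X$ been of order two, $m+2$ blocks would have given an exact description.
\end{Example}

\begin{Remark}\label{rem-exact}
Fawzi's proof \cite{Faw1} uses the values $(x-u)^2(x-v)^2$, in which $x$ belongs to a point of the cone and $(u,v)$ to a valid inequality. Folding works for $(x-u)^2$ as it does in Example \ref{ex1}. So on bounded sets, $(x-u)^2(x-v)^2$ is within $\eps$ of a sum of $O(\log^2(1/\eps))$ nonnegative products. Hence the obstruction behind Theorem \ref{thm1} has to be a different one.
\end{Remark}

\subsection{Proof of Theorem \ref{thm1}}\label{sec-proof1}

The argument has three steps. Lemma \ref{lem-round} turns a lift into a decomposition of $(p\cdot q)^2$, and we view $p$ as a point and $q$ as a hyperplane. Some terms of the decomposition must be much larger when $p$ narrowly misses $q$ than when $p$ lies on $q$. Lemmas \ref{lem-fourier} and \ref{lem-plane} show that in the plane, such a term must be concentrated on a small set. Lemma \ref{lem-sum} then adds up this concentration over all coordinates, and concludes that there are many terms.

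\begin{Lemma}\label{lem-round}
Suppose a set $P$ with a $(k,N)$-lift is within distance $\eps\le1$ of $K_n$. Fix a ball in $\R^n$ centered at the origin. There are measurable maps $a_j,b_j$ from this ball to $\R^k$, with $|a_j|,|b_j|\le C$, such that for all $p,q$ in the ball
\[
\Biggl|\Bigl(\sum_{j=1}^{k^2(N+1)}(a_j(p)\cdot b_j(q))^2\Bigr)^{1/2}-|p\cdot q|\Biggr|\le C\sqrt\eps .
\]
\end{Lemma}

\begin{proof}
By scaling, we may work in the unit ball. Take a finite $\sqrt\eps$-net of it. For $p$ in the net, choose $X_p\in P$ with $\|X_p-pp^\top\|\le\eps$. For $q$ in the net, the function $\ell_q(X)=q^\top Xq+\eps$ is nonnegative on $P$, and
\[
0\le\ell_q(X_p)-(p\cdot q)^2\le2\eps .
\]
Apply Proposition \ref{prop} to the $X_p$ and the $\ell_q/3$, and multiply the $b_j$ by $\sqrt3$. Then extend $a_j$ and $b_j$ to the ball by rounding to the net.
\end{proof}

From now on, a {\em point} is a pair $(x,z)\in\R^d\times\R$. A pair $(y,w)\in\R^d\times\R$ stands for the {\em hyperplane} $z=x\cdot y+w$. For a function $a$ on points, a function $b$ on hyperplanes, and a shift $s$, we let
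\[
\rho_s(a,b)=\iiint a(x,\,x\cdot y+w+s)\,b(y,w)\,dx\,dy\,dw .
\]
This is the weight of the pairs in which the point lies at height $s$ above the hyperplane. We allow $s$ to be a measurable function of $x$. The next lemma says that $\rho_s$ hardly depends on $s$.

\begin{Lemma}\label{lem-fourier}
Let $d=1$, let $a$ and $b$ be bounded, measurable and compactly supported, and suppose $|s(x)|\le\sigma$ for all $x$. Then
\[
|\rho_s(a,b)-\rho_0(a,b)|\le4\sqrt\sigma\,\|a\|_2\|b\|_2 .
\]
\end{Lemma}

\begin{proof}
Let $\hat a(x,\xi)=\int a(x,z)e^{-i\xi z}dz$, and define $\hat b$ likewise. By Plancherel's theorem in the variable $w$,
\[
\rho_s(a,b)-\rho_0(a,b)=\frac1{2\pi}\int\!\!\iint\hat a(x,\xi)\bigl(e^{i\xi s(x)}-1\bigr)\,e^{i\xi xy}\,\overline{\hat b(y,\xi)}\,dx\,dy\,d\xi .
\]
For fixed $\xi\ne0$, the operator with kernel $e^{i\xi xy}$ has norm $\sqrt{2\pi/|\xi|}$ on $L^2(\R)$, again by Plancherel. Moreover,
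\[
|e^{i\xi s(x)}-1|\le\min\{2,|\xi|\sigma\}\le\sqrt{2|\xi|\sigma}.
\]
So the inner double integral is at most $\sqrt{4\pi\sigma}\,\|\hat a(\cdot,\xi)\|_2\|\hat b(\cdot,\xi)\|_2$ in absolute value. We integrate over $\xi$, and finish by Cauchy--Schwarz and Plancherel.
\end{proof}

We next restate this estimate in terms of entropy. Suppose $\rho_0$ is much smaller than $\rho_\sigma$, and we draw a point and a line according to their weight in $\rho_\sigma$. Then the line reveals a lot about the point, or the point reveals a lot about the line.

\begin{Lemma}\label{lem-plane}
Let $d=1$ and $0<\sigma<1$. Let $a,b\ge0$ be bounded and measurable, with compact support in $[0,1]\times\R$, and suppose $\rho:=\rho_\sigma(a,b)>0$. Draw $(x,y,w)$ with density $a(x,z)b(y,w)/\rho$, where $z=xy+w+\sigma$. Then, with $\eta=\rho_0(a,b)/\rho$,
\[
h(x\mid y,w)+h(y\mid x,z)\le-(1-\eta)\log(1/\sigma)+60 .
\]
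\end{Lemma}

\begin{proof}
Define
\[
\bar a(y,w)=\int a(x,xy+w+\sigma)\,dx,\qquad\bar b(x,z)=\int b(y,z-xy-\sigma)\,dy .
\]
Then $(x,z)$ has density $a\bar b/\rho$, and $(y,w)$ has density $b\bar a/\rho$. The conditional density of $x$ given $(y,w)$ is $a/\bar a$, and that of $y$ given $(x,z)$ is $b/\bar b$. Their product is $uv$, where
\[
u=a/\bar b\ \text{ depends only on }(x,z),\qquad v=b/\bar a\ \text{ depends only on }(y,w).
\]
Thus the sum of entropies that we must bound is $-\E\log(uv)$.

For integers $i$ and $l$, let $A_i=\{2^i\le u<2^{i+1}\}$ and $B_l=\{2^l\le v<2^{l+1}\}$. Let $\alpha_i$ be the probability that $(x,z)\in A_i$, and $\beta_l$ the probability that $(y,w)\in B_l$. We have
\[
\|a\one_{A_i}\|_2^2\le2^{i+1}\int_{A_i}a\bar b=2^{i+1}\rho\alpha_i,\qquad\text{and similarly}\qquad\|b\one_{B_l}\|_2^2\le2^{l+1}\rho\beta_l .
\]
So by Lemma \ref{lem-fourier}, the probability of $A_i\times B_l$ is at most
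\[
\rho_0(a\one_{A_i},b\one_{B_l})/\rho+8\sqrt\sigma\,2^{(i+l)/2}\sqrt{\alpha_i\beta_l}.
\]
Fix $\Lambda>0$, and add these bounds over all $i,l$ with $2^{i+l}\le\Lambda$. The first terms add up to at most $\eta$. For each value of $i+l$, the numbers $\sqrt{\alpha_i\beta_l}$ add up to at most $1$, by Cauchy--Schwarz. Summing a geometric series, we get
\begin{equation}\label{tail}
\Pr(uv\le\Lambda)\le\eta+28\sqrt{\sigma\Lambda}.
\end{equation}
The two conditional densities live on $[0,1]$, so each is below $e^{-s/2}$ with probability at most $e^{-s/2}$. Hence $\Pr(uv<e^{-s})\le2e^{-s/2}$. Combining this with \eqref{tail},
\[
\E\log(uv)\ge\int_0^{\log(1/\sigma)}\bigl(1-\eta-28\sqrt\sigma\,e^{s/2}\bigr)ds-\int_0^\infty2e^{-s/2}ds\ge(1-\eta)\log(1/\sigma)-60 .\qedhere
\]
\end{proof}

\begin{Definition}
Let $\mathcal X_d=[0,1]^d\times[0,d+2]$ and $\mathcal Y_d=[0,1]^d\times[0,1]$. A function $F\ge0$ on $\mathcal X_d\times\mathcal Y_d$ is {\em $\delta$-accurate} if everywhere
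\[
\Bigl|\sqrt{F(x,z;y,w)}-|z-x\cdot y-w|\Bigr|\le\delta .
\]
\end{Definition}

The following lemma is the heart of the proof.

\begin{Lemma}\label{lem-sum}
Fix $d\ge1$. Suppose $F=\sum_{j=1}^Ta_j(x,z)b_j(y,w)$ is $\delta$-accurate, where the $a_j$ and $b_j$ are nonnegative, bounded and measurable. Then
\[
T\gtrsim\delta^{-\max\{d/2,\,d-2\}}.
\]
\end{Lemma}

\begin{proof}
Let $\sigma=\delta(1+\sqrt{\log(1/\delta)})$, and assume $\delta$ is so small that $2\delta\le\sigma<1$. Extend the $a_j$ and $b_j$ by zero. Let $\rho_j=\rho_\sigma(a_j,b_j)$ and $Z=\sum_j\rho_j$. Accuracy gives
\begin{equation}\label{Z}
Z\ge(\sigma-\delta)^2\ge\frac{\sigma^2}4,\qquad\frac1Z\sum_j\rho_0(a_j,b_j)\le\frac{\delta^2}{(\sigma-\delta)^2}=\frac1{\log(1/\delta)}.
\end{equation}
Draw an index $J$ with $\Pr(J=j)=\rho_j/Z$. Given $J=j$, draw $(x,y,w)$ with density $a_j(x,z)b_j(y,w)/\rho_j$, where $z=x\cdot y+w+\sigma$. Let
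\[
H=h(x,y,w\mid J)=h(x,y,z\mid J);
\]
the two entropies agree since passing from $w$ to $z$ preserves volume. Without conditioning on $J$, the density of $(x,y,w)$ is $F/Z\le(\sigma+\delta)^2/(\sigma-\delta)^2\le9$. Therefore
\begin{equation}\label{H}
H\ge-\log(9T).
\end{equation}

\medskip\noindent{\bf Step 1: one coordinate.}
Fix $i\in\{1,\dots,d\}$. Write $x_{<i}$ for $(x_1,\dots,x_{i-1})$, and so on. Condition on $W_i=(J,x_{<i},y_{>i})$, and let
\[
z'=z-x_{>i}\cdot y_{>i},\qquad w'=w+x_{<i}\cdot y_{<i},\qquad\text{so that}\qquad z'=x_iy_i+w'+\sigma .
\]
For a given value of $W_i$, define two functions on the plane by
\[
\tilde a(x_i,z')=\int a_J(x,\,z'+x_{>i}\cdot y_{>i})\,dx_{>i},\qquad
\tilde b(y_i,w')=\int b_J(y,\,w'-x_{<i}\cdot y_{<i})\,dy_{<i}.
\]
By Fubini's theorem, for every $t$
\[
\rho_t(a_J,b_J)=\iint\rho_t(\tilde a,\tilde b)\,dx_{<i}\,dy_{>i}.
\]
In the same way, $W_i$ has density $\rho_\sigma(\tilde a,\tilde b)/Z$. Given $W_i$, the density of $(x_i,y_i,w')$ is proportional to $\tilde a(x_i,z')\tilde b(y_i,w')$. So Lemma \ref{lem-plane} applies for almost every value of $W_i$. By \eqref{Z}, the average of its parameter $\eta=\rho_0(\tilde a,\tilde b)/\rho_\sigma(\tilde a,\tilde b)$ is at most $1/\log(1/\delta)$. Averaging over $W_i$ gives
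\begin{equation}\label{one}
h(x_i\mid y_i,w',W_i)+h(y_i\mid x_i,z',W_i)\le-\ell,\qquad\text{where }\ \ell=\log(1/\sigma)-61 .
\end{equation}

\medskip\noindent{\bf Step 2: all coordinates.}
The variables $(x_{<i},y,w,J)$ determine $(y_i,w',W_i)$, and the variables $(y_{>i},x,z,J)$ determine $(x_i,z',W_i)$. Hence \eqref{one} implies
\[
h(x_i\mid x_{<i},y,w,J)+h(y_i\mid y_{>i},x,z,J)\le-\ell .
\]
We add these inequalities over $i$. By the chain rule, $h(x\mid y,w,J)+h(y\mid x,z,J)\le-d\ell$, that is,
\begin{equation}\label{all}
2H\le-d\ell+h(x,z\mid J)+h(y,w\mid J).
\end{equation}

\medskip\noindent{\bf Step 3: the marginals.}
We bound the last two terms of \eqref{all} in two ways. First, their sum is at most $\log(d+2)$, by the volumes of $\mathcal X_d$ and $\mathcal Y_d$. With \eqref{H} this gives
\[
T\ge c\,\sigma^{-d/2}.
\]
Second, given $J=j$, apply Gibbs' inequality with the densities $a_j/\|a_j\|_1$ and $b_j/\|b_j\|_1$. Since $h(x,y,w\mid J=j)=-\E\log(a_jb_j/\rho_j)$, we get
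\[
h(x,z\mid J=j)+h(y,w\mid J=j)\le h(x,y,w\mid J=j)+\log\frac{\|a_j\|_1\|b_j\|_1}{\rho_j}.
\]
Now $\sum_j\|a_j\|_1\|b_j\|_1=\int F\le(d+3)^3$. So averaging over $j$, Jensen's inequality and \eqref{Z} yield
\[
h(x,z\mid J)+h(y,w\mid J)\le H+\log(C/\sigma^2).
\]
Plugging this into \eqref{all}, we find $H\le-d\ell+\log(C/\sigma^2)$. Then \eqref{H} gives
\[
T\ge c\,\sigma^{-(d-2)}.
\]
Since $\sigma\le2\delta\sqrt{\log(1/\delta)}$, the lemma follows.
\end{proof}

We now pass from scalar terms to the vector valued terms that Lemma \ref{lem-round} provides.

\begin{Lemma}\label{lem-vector}
Fix $d,k\ge1$. Suppose $F=\sum_{j=1}^T(a_j(x,z)\cdot b_j(y,w))^2$ is $\delta$-accurate, where the $a_j$ and $b_j$ are measurable maps to $\R^k$ of norm at most $C$.
\begin{enumerate}
\item If $k\le2$, then $T\gtrsim\delta^{-\max\{d/2,\,d-2\}}$.
\item For any $k$, we have $T\gtrsim\delta^{-2(d-k-1)/(k+1)}$.
\end{enumerate}
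\end{Lemma}

\begin{proof}
For the first item we may assume $k=2$ and $T\le\delta^{-d}$. By Example \ref{ex1}, each term is within $\delta^2/T$ of a sum of $O(\log(1/\delta))$ nonnegative products. The sum of all these products is $2\delta$-accurate, so Lemma \ref{lem-sum} applies to it.

For the second item, take an $\eta$-net of the unit sphere of $\R^k$, with $\eta=\delta/\sqrt T$ and with $O(\eta^{-(k-1)})$ elements. Round the direction of each $a_j(x,z)$ to this net, and keep its length. Each $a_j\cdot b_j$ changes by at most $C\eta$, so $\sqrt F$ changes by at most $C\delta$. The $j$th term becomes
\[
\sum_{\nu\text{ in the net}}\bigl(|a_j|^2\,\one_{a_j\text{ is rounded to }\nu}\bigr)\,(\nu\cdot b_j)^2,
\]
which is a sum of nonnegative products. Lemma \ref{lem-sum} gives $T(\sqrt T/\delta)^{k-1}\gtrsim\delta^{-(d-2)}$, as wanted.
\end{proof}

The upper bounds come from a routine discretization.

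\begin{Lemma}\label{lem-upper}
For $n>k\ge2$ we have $N_k(n,\eps)\le C\eps^{-(n-k)/2}$. Also, $N_1(n,\eps)\le C\eps^{-(n-2)/2}\log(1/\eps)$.
\end{Lemma}

\begin{proof}
Consider the subspaces $\R^{k-1}\oplus\R\nu$ of $\R^n$, where $\nu$ runs over a $\sqrt\eps$-net of the unit sphere of $\R^{n-k+1}$ in the angular metric. There are $O(\eps^{-(n-k)/2})$ of them, and every unit vector is within angle $\sqrt\eps$ of one of them. Let $P$ consist of the matrices with trace at most $1$ whose restriction to each of these subspaces is positive semidefinite.

For linear programs, we start with $k=2$ and relax each $2\times2$ constraint as in \cite{BTN}. That is, we use a cone with a $(1,O(\log(1/\eps)))$-lift, which lies between $\{B\succeq0\}$ and $\{B\succeq-\eps\trace(B)I\}$.

In both cases $K_n\subseteq P$, and $v^\top Xv\ge-2\eps\|X\|$ for all $X\in P$ and all unit vectors $v$ in the subspaces. Suppose the least eigenvalue of $X\in P$ is $-\mu<0$. Then $\|X\|\le1+n\mu$. Choosing $v$ within angle $\sqrt\eps$ of a corresponding eigenvector, we get
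\[
-2\eps\|X\|\le v^\top Xv\le-\mu/2+\eps\|X\|.
\]
So $\mu\le12\eps$ when $\eps$ is small, and $X$ is within $C\eps$ of $(X+\mu I)/(1+n\mu)\in K_n$. Rescaling $\eps$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $d=n-2$. We apply Lemma \ref{lem-round} to the vectors
\[
p=(x,z,1),\qquad q=(-y,1,-w),\qquad\text{for which}\qquad p\cdot q=z-x\cdot y-w .
\]
We obtain a $\delta$-accurate function as in Lemma \ref{lem-vector}, with $\delta=C\sqrt\eps$ and $T=k^2(N+1)$. The first item of that lemma gives the lower bound, and Lemma \ref{lem-upper} gives the upper bound.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}\label{sec-proof2}

The delicate case is $n=k+1$. Here we replace lines by graphs of polynomials of degree less than $k$, and study a single term $a\cdot b$. Suppose we keep only the graphs through one well chosen point $p_0$. Then all their vectors $b$ are nearly orthogonal to $a(p_0)$. So the degree of the polynomials and the dimension of the vectors both drop by one, and we can use induction.

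\begin{Lemma}\label{lem-block}
Fix $r\ge2$ and $R\ge1$. Let $Q$ be the set of univariate polynomials of degree less than $r$ with coefficients in $[-R,R]$, with Lebesgue measure on the coefficients. Let
\[
a:[0,1]\times\R\to\R^r,\qquad b:Q\to\R^r,\qquad s:[0,1]\to[-\sigma,\sigma]
\]
be measurable, with $|a|,|b|\le1$, and let $0<\tau\le1/2$. Suppose
\begin{equation}\label{on}
|a(x,f(x))\cdot b(f)|\le8^{-r}\tau\qquad\text{for all }(x,f)\in[0,1]\times Q .
\end{equation}
Then the measure $\theta$ of the set
\[
S=\{(x,f)\in[0,1]\times Q\,:\,|a(x,f(x)+s(x))\cdot b(f)|\ge\tau\}
\]
satisfies $\theta\le C\log^2(1/\tau)\,\sigma^{\kappa_r}$, where $\kappa_r=1/(2^r-2)$ and $C$ depends only on $r$ and $R$.
\end{Lemma}

\begin{proof}
We may assume $\sigma\le1$ and $\theta>0$. Then only points $(x,z)$ with $|z|\le rR+1$ matter, and we ignore all others. On $S$, both vectors have norm in $[\tau,1]$. We cover this range by $L=O(\log(1/\tau))$ intervals of the form $(\lambda/2,\lambda]$.

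\medskip\noindent{\bf Case 1: $r=2$.}
There are $\lambda$ and $\mu$ such that the part of $S$ with $|a|\in(\lambda/2,\lambda]$ and $|b|\in(\mu/2,\mu]$ has measure at least $\theta/L^2$. We discard all points and lines whose vectors have other norms. Let $\phi=\tau/(\lambda\mu)$, and note that $\phi\le1$.

Let $\alpha\in\R/\pi\mathbb Z$ be the direction of $a$, and let $\beta\in\R/\pi\mathbb Z$ be the direction orthogonal to $b$. If $\Delta\in[0,\pi/2]$ is the distance between $\alpha$ and $\beta$, then $|a\cdot b|=|a||b|\sin\Delta$. So on $S$ we have $\Delta\ge\phi$. On the other hand, if the point lies on the line, then \eqref{on} gives $\sin\Delta\le\phi/16$, and hence $\Delta<\phi/10$.

Cut $\R/\pi\mathbb Z$ into equal arcs of length between $\phi/10$ and $\phi/3$. Color the arcs red or blue, independently and uniformly at random. Let $A$ be the set of points whose $\alpha$ is in a red arc. Let $B$ be the set of lines whose $\beta$ is in a blue arc with two blue neighbors. No point of $A$ lies on a line of $B$, so $\rho_0(\one_A,\one_B)=0$. Each remaining pair of $S$ falls into $A\times B$ with probability $1/16$. Hence for some coloring, Lemma \ref{lem-fourier} gives
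\[
\frac\theta{16L^2}\le\rho_s(\one_A,\one_B)\le C\sqrt\sigma .
\]

\medskip\noindent{\bf Case 2: $r\ge3$.}
We assume the lemma for $r-1$. Choose $\lambda$ so that, with $A=\{(x,z):|a(x,z)|\in(\lambda/2,\lambda]\}$, the set
\[
S_A=\{(x,f)\in S\,:\,(x,f(x)+s(x))\in A\}
\]
has measure at least $\theta_1:=\theta/L$. For $f\in Q$, let $e(f)$ be the measure of $\{x:(x,f)\in S_A\}$. Let $D_s(f)$ be the measure of $\{x:(x,f(x)+s(x))\in A\}$, and let $D_0(f)$ be the same with $s=0$. Then $D_s\ge e$, and $\|e\|_2\ge c\theta_1$ by Cauchy--Schwarz.

Fix the terms of degree at least two in $f$, and subtract them from the $z$ coordinate. This preserves the area of $A$ and turns the graphs into lines, so Lemma \ref{lem-fourier} applies. Integrating over the fixed coefficients, we get
\[
\int_QeD_0\ge\int_QeD_s-C\sqrt\sigma\,\|e\|_2\ge\|e\|_2^2-C\sqrt\sigma\,\|e\|_2 .
\]
If $\|e\|_2\le2C\sqrt\sigma$, then $\theta=O(L\sqrt\sigma)$ and we are done. Otherwise $\int_QeD_0\ge c\theta_1^2$. In other words, the triples $(x_0,x,f)$ with
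\[
(x_0,f(x_0))\in A\qquad\text{and}\qquad(x,f)\in S_A
\]
have measure at least $c\theta_1^2$. At least half of this measure remains if we also require $|x-x_0|>\zeta$, where $\zeta=c'\theta_1^2$ for a small enough constant $c'$.

Now write $f(x)=z_0+(x-x_0)g(x)$, where $z_0=f(x_0)$. For fixed $x_0$, the map $f\mapsto(z_0,g)$ is linear and preserves volume. Further, $z_0$ and the coefficients of $g$ are at most $rR$ in absolute value. By averaging, we can fix $(x_0,z_0)\in A$ so that the pairs $(x,g)$ with $(x,f)\in S_A$ and $|x-x_0|>\zeta$ have measure at least $c\theta_1^2$.

Let $a_0=a(x_0,z_0)$, and let $\Pi$ be the orthogonal projection onto $a_0^\perp\cong\R^{r-1}$. Take any point of $A$, and any $f\in Q$ with $f(x_0)=z_0$. By \eqref{on}, their vectors satisfy
\begin{equation}\label{proj}
|\Pi a\cdot\Pi b-a\cdot b|\le\frac{|a|}{|a_0|}\,|a_0\cdot b|\le2\cdot8^{-r}\tau .
\end{equation}
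We define new data by
\[
a'(x,z')=\Pi a(x,\,z_0+(x-x_0)z'),\qquad b'(g)=\Pi b(f),\qquad s'(x)=\frac{s(x)}{x-x_0}.
\]
Here we set $a'$ and $s'$ to zero if $|x-x_0|\le\zeta$. We also set $a'$ to zero if the argument of $a$ is not in $A$, and $b'$ to zero if $f\notin Q$.

By \eqref{proj}, the new data satisfy the assumptions of the lemma with $r-1$, $rR$, $\tau/2$ and $\sigma/\zeta$ in place of $r$, $R$, $\tau$ and $\sigma$; indeed, $3\cdot8^{-r}\tau\le8^{-(r-1)}\tau/2$. Again by \eqref{proj}, the new set $S$ contains the pairs $(x,g)$ found above. So the induction hypothesis gives
\[
\theta_1^2\le C\log^2(1/\tau)\,(\sigma/\theta_1^2)^{\kappa_{r-1}}.
\]
Since $\kappa_r=\kappa_{r-1}/(2+2\kappa_{r-1})$, we deduce $\theta_1\le C\log(1/\tau)\,\sigma^{\kappa_r}$. As $\theta=L\theta_1$, the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The upper bound is in Lemma \ref{lem-upper}. The exponent $(n-k-3)/(k+1)$ follows as in the proof of Theorem \ref{thm1}, using the second item of Lemma \ref{lem-vector}.

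For the other exponent, let $Q$ be as in Lemma \ref{lem-block} with $r=k$ and $R=1$. For $x\in[0,1]$, $|z|\le k+1$ and $f=\sum_if_ix^i\in Q$, let
\[
p=(1,x,\dots,x^{k-1},z),\qquad q=(-f_0,\dots,-f_{k-1},1),
\]
padded with zeros to length $n$. Then $p\cdot q=z-f(x)$. Lemma \ref{lem-round} gives $T=k^2(N+1)$ terms $a_j\cdot b_j$, with error $\delta=C\sqrt\eps$. We extend the $a_j$ by zero to all other $z$.

Let $\sigma=2\cdot8^k\sqrt T\,\delta$. If $\sigma>1$, then $T\ge c/\eps$ and we are done. So assume $\sigma\le1$. When $z=f(x)$, we have $|a_j\cdot b_j|\le\delta$ for all $j$. When $z=f(x)+\sigma$, there is a $j$ with
\[
|a_j\cdot b_j|\ge\frac{\sigma-\delta}{\sqrt T}\ge8^k\delta .
\]
Thus a single $j$ has this last property on a set of pairs $(x,f)$ of measure at least $1/T$. We divide $a_j$ and $b_j$ by a constant to make their norms at most one, and apply Lemma \ref{lem-block}. We obtain
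\[
1/T\le C\log^2(1/\eps)\,(T\eps)^{\kappa_k/2}.
\]
Hence $T\gtrsim\eps^{-\kappa_k/(2+\kappa_k)}$, and $\kappa_k/(2+\kappa_k)=1/(2^{k+1}-3)$.
\end{proof}

\begin{Remark}
Binary variables do not help much. A formulation with $s$ binary variables describes a union of $2^s$ sets, each with a $(k,N)$-lift. In Lemma \ref{lem-round} we can apply Proposition \ref{prop} to each of these sets separately, and let its $a_j$ vanish at the points $p$ assigned to the other sets. So the lower bounds of both theorems hold for $2^s(N+1)$. In particular, even mixed binary second order cone approximations of \eqref{big} have size exponential in $m$.
\end{Remark}

\section{When we do not even approximate}\label{sec-exact}

So far we have allowed an error $\eps$. We now give two consequences in which no error parameter appears. The first concerns exact feasibility with rational data: a substitute for a $3\times3$ block that is correct on all $L$ bit inputs must have size exponential in $L$.

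\begin{Corollary}\label{cor}
Let $G_L$ be the set of matrices in $\Sym^3$ whose entries are multiples of $2^{-L}$. Suppose $P$ has a $(2,N)$-lift and $P\cap G_L=K_3\cap G_L$. Then $N\ge2^{L/4}/L^C$ for large $L$.
\end{Corollary}

\begin{proof}
By Theorem \ref{thm1}, it suffices to show that $P$ is within distance $C2^{-L}$ of $K_3$. The set $K_3$ contains a ball of constant radius around $X_0=I/6$. So for $X\in K_3$ and $s\in[0,1]$, it contains a ball of radius $cs$ around $(1-s)X+sX_0$. For $s=C2^{-L}$ this ball contains a point of $G_L$, and that point is in $P$. Hence $X$ is within $C2^{-L}$ of $P$.

Since $P$ is convex and contains $K_3\cap G_L$, it also contains a ball of constant radius around $X_0$. Suppose $Y\in P$ is at distance $D>0$ from $K_3$, and first assume $D\le1$. Then $P$ contains a ball of radius $cs$ around $(1-s)Y+sX_0$. When $s$ is a small constant times $D$, this ball misses $K_3$, so it contains no point of $G_L$. Thus $D\le C2^{-L}$. The case $D>1$ cannot occur, since by convexity $P$ would then have a point at distance exactly $1$ from $K_3$.
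\end{proof}

The second consequence concerns a natural family of polytopes. For fixed $m\ge2$, let
\[
Q_{m,M}=\operatorname{conv}\bigl\{(u,uu^\top)\,:\,u\in\{0,1,\dots,M\}^m\bigr\}.
\]
Optimizing a linear function over $Q_{m,M}$ is the same as optimizing a quadratic function of $m$ bounded integer variables. This polytope has dimension at most $m(m+3)/2$, and it has $V=(M+1)^m$ vertices. Its extension complexity is the least $N$ for which it has a $(1,N)$-lift, and this is clearly at most $V$.

\begin{Theorem}\label{thm3}
Fix $m\ge2$ and $k\le2$. For large $M$, every $(k,N)$-lift of $Q_{m,M}$ satisfies
\[
N\ge M^{\max\{(m-1)/2,\,m-3\}}/\log^CM .
\]
In particular, the extension complexity of $Q_{m,M}$ is at least $V^{1-3/m-o(1)}$.
\end{Theorem}

\begin{proof}
Let $d=m-1$. We identify $u$ with the point $(x,z)\in\mathcal X_d$ given by
\[
x=(u_1,\dots,u_d)/M,\qquad z=(d+2)u_m/M .
\]
For any $(y,w)\in\mathcal Y_d$, the expression $(z-x\cdot y-w)^2$ is an affine function of $(u,uu^\top)$. On $Q_{m,M}$ it is nonnegative, and bounded by a constant. We let $(y,w)$ run over the grid with spacing $1/M$, and apply Proposition \ref{prop} to these functions (suitably scaled) and to the vertices of $Q_{m,M}$. Then we extend the resulting vectors to $\mathcal X_d$ and $\mathcal Y_d$ by rounding to the grids. This gives a $(C/M)$-accurate function with $k^2(N+1)$ terms, and the first item of Lemma \ref{lem-vector} completes the proof.
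\end{proof}

For instance, the five dimensional polytope $Q_{2,M}$ has extension complexity at least $V^{1/4-o(1)}$. For $m=7$ the exponent is $4/7$, so extension complexity in fixed dimension is not bounded by a constant times $\sqrt V$.

\section{Conclusion}\label{sec-concl}

Blocks of order two are enough to create exponential size solutions, and they are enough to detect the hierarchy of variables found in \cite{PT}. We showed that they cannot imitate general SDPs: for a single block of order three, the cost is exponential in the number of correct digits. The same gap appears between any two consecutive orders beyond two. The reason is geometric. Whether two angles agree can be tested one bit at a time, but whether a point lies on a line cannot.

We close with three questions. First, what is the exact exponent in Theorem \ref{thm1}? For $n=3$ it lies between $1/4$ and $1/2$, and we expect that the upper bound $(n-2)/2$ is the truth for all $n$. Second, is the exponent for $n=k+1$ bounded away from zero as $k$ grows? Our induction loses a factor of about two with each step. Third, can an adaptive method, which builds a new second order cone model at each iterate, solve an SDP with $3\times3$ blocks in a number of rounds that is polynomial in the input size and in $\log\log(1/\eps)$? Our bounds do not apply to such methods, and a positive answer would be a real step toward understanding the complexity of \eqref{P}.

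\end{document}
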